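\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
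\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\title{Modality of parabolic subgroups and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a parabolic subgroup of a complex reductive group, and let
$\fu$ be the Lie algebra of its unipotent radical. For every $P$ we
determine the number of parameters of those $P$-orbits in $\fu$ that
are stable under scalar multiplication. The formula is in terms of
dimensions of spaces of cusp forms for $\SL_2(\Z)$. When $\fu$ has
nilpotency class at most five, we show that this number is the modality
of $P$ on $\fu$, and that it equals the rank of a $\Z/6$-grading in the
sense of Vinberg. This gives one proof, without case distinctions or
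computer calculations, of all finite cases in the classification of
Hille, J\"urgens and R\"ohrle, and it explains the exceptions in that
classification. Our method attaches a modular differential equation to
an orbit, and studies its monodromy as a representation of a $(2,3,N)$
triangle group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, let $P$ be a parabolic
subgroup, and write $\fu$ for the Lie algebra of the unipotent radical
of $P$. The \emph{modality} $\md(P:\fu)$ is the largest number of
parameters in a family of $P$-orbits in $\fu$. Its systematic study goes
back to V.~Popov and G.~R\"ohrle \cite{PR}, and general lower bounds were
given in \cite{Ro}. The parabolic subgroups of modality zero, that is,
with finitely many orbits, were classified by L.~Hille and R\"ohrle
\cite{HR} for classical groups, and by U.~J\"urgens and R\"ohrle
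\cite{JR} for exceptional groups. Write $\ell$ for the nilpotency class
of $\fu$. The number of orbits is finite for $\ell\le4$ and infinite for
$\ell\ge6$. For $\ell=5$ it is infinite apart from a short list of
exceptions in types $D_r$, $E_6$ and $E_7$.

In those papers finiteness rests on quasi-hereditary algebras for
$\GL_n$, and on computer calculations for the exceptional groups.
Infinite families come from dimension counts. The same division appears
in the work of S.~Goodwin, Hille and R\"ohrle \cite{GHR} on metabelian
ideals. There a dimension count on the degree one part of a grading
gives the infinite cases, and Auslander--Reiten quivers give the finite
ones.

Here we ask what such counts yield for an arbitrary reductive group, and
when they give the whole answer. Theorem \ref{T:main} evaluates the best
possible count for every $P$, and proves that it is the modality when
$\ell\le5$.

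\smallskip

Fix a maximal torus $T$ and a Borel subgroup $B$ with $T\sub B\sub P$.
Let $\Phi\supseteq\Phi^+$ be the roots and the positive roots, let
$L\supseteq T$ be the Levi factor of $P$, and let $\Phi_L$ be its root
system. By a \emph{subsystem} we mean a closed symmetric subset
$\Psi\sub\Phi$, possibly empty, and we put $\Psi^+=\Psi\cap\Phi^+$. If
$m_1,\dots,m_s$ are the exponents of $\Psi$, set
$$
\sigma(\Psi)=\sum_{i=1}^s\Bigl(m_i-\Bigl\lfloor\frac{m_i}2\Bigr\rfloor
-\Bigl\lfloor\frac{m_i}3\Bigr\rfloor-1\Bigr)
=\sum_{i=1}^s\dim\cS_{2m_i+2},
$$
where $\cS_k$ is the space of cusp forms of weight $k$ for $\SL_2(\Z)$.
The function $\sigma$ is additive over irreducible components, and its
values are in Table \ref{Tab:sigma}. Define
$$
\mu(P)=\max_{\Psi}\bigl(\sigma(\Psi)-|\Psi^+\cap\Phi_L|\bigr).
$$
Call $x\in\fu$ \emph{conical} if $\C^\times x\sub P\cdot x$, and write
$\fu^{\mathrm{con}}$ for the set of conical elements.

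Let $\chi\in\ft=\Lie T$ take the value $0$ on the simple roots of $L$ and
$1$ on the other simple roots. Let $\fg(i)$ be the $i$-eigenspace of
$\ad\chi$ on $\fg=\Lie G$. Then $\ell$ is the largest $i$ with
$\fg(i)\ne0$. If $\ell\le5$, reduction of degrees modulo $6$ gives a
$\Z/6$-grading with
$$
\fg_{\bar0}=\fl=\Lie L,\qquad \fg_{\bar1}=\fg(1)\oplus\fg(-5).
$$
We write $r(P)$ for its \emph{rank}, the largest dimension of a subspace
of $\fg_{\bar1}$ consisting of commuting semisimple elements. By
\cite{Vi}, we have $r(P)=\dim\fg_{\bar1}/\!\!/L$.

\begin{thm}\label{T:main}
Let $P$ be a parabolic subgroup of a connected reductive group over $\C$.
\begin{enumerate}
\item We have $\md(P:\fu^{\mathrm{con}})=\mu(P)$. In particular,
$\md(P:\fu)\ge\mu(P)$.
\item If $\ell\le5$, then $\md(P:\fu)=\mu(P)=r(P)$.
\item The number of $P$-orbits in $\fu$ is finite if and only if
$\ell\le5$ and every element of $\fg(1)\oplus\fg(-5)$ is nilpotent.
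\end{enumerate}
\end{thm}

\renewcommand{\arraystretch}{1.6}
\begin{table}[hbt]
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline $\Psi$ & $A_r$ & $B_r,\ C_r$ & $D_r$ & $G_2$ & $F_4$ & $E_6$ &
$E_7$ & $E_8$\\
\hline $\sigma(\Psi)$ & $\lfloor\frac{(r-2)^2+3}{12}\rfloor$ &
$\lfloor\frac{r(r-1)}6\rfloor$ & $\sigma(B_{r-1})+\dim\cS_{2r}$ &
$1$ & $4$ & $5$ & $10$ & $20$\\ \hline
\end{tabular}
\bigskip\caption{The values of $\sigma$}\label{Tab:sigma}
\end{table}

\begin{rems}
(i). Parts (1) and (2) do not use the classification. Part (3) uses only
the known fact that there are infinitely many orbits when $\ell\ge6$.
For $\ell\le4$ we have $\fg(-5)=0$, so finiteness is immediate from (2).
The exceptions with $\ell=5$ are exactly the gradings of rank zero.

(ii). Part (2) determines the modality in the boundary case $\ell=5$ for
all types. For $\GL_n$ with six blocks $d_1,\dots,d_6$, which is the tame
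case of \cite{BH}, the space $\fg_{\bar1}$ consists of representations of
a cyclic quiver, and the modality is $\min d_i$. For $\mathrm{SO}_{2r}$
with blocks $(d_1,d_2,d_3,d_3,d_2,d_1)$ and $d_1,d_3\ge2$, it is
$\lfloor\frac12\min d_i\rfloor$. This vanishes just when $d_2=1$, which
is the exception found in \cite{HR}. For $E_8$ with $L$ of type
$A_4+A_3$ the modality is $4$, because $\mu(P)\ge20-16$ and a
$\Z/6$-grading has rank at most $\frac12\rank G$.

(iii). For a Borel subgroup, $\sigma(\Phi)$ agrees with the modalities
found by computer in types $A_{10},\dots,A_{15}$, see \cite{GG}, and in
type $E_8$, see \cite{GMR}.

(iv). It is natural to ask whether $\md(P:\fu)=\mu(P)$ for every $P$. We
do not prove this for $\ell\ge6$. By (1), a family with more than
$\mu(P)$ parameters would have to consist, generically, of non-conical
orbits.
\end{rems}

The proof occupies the next section. The lower bound in (1) is a
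dimension count like that of \cite{GHR}. For the upper bound we pass to
the dual module $\fg/\fp$, where $\fp=\Lie P$. To a homogeneous element
whose stabilizer contains no non-central torus we attach a differential
equation with modular coefficients. Its monodromy is a representation of
a $(2,3,N)$ triangle group, and duality in the cohomology of that group
bounds the number of parameters. If $\ell\le5$ we may take $N=6$. The
triangle group is then virtually abelian, and this forces every orbit in
$\fg/\fp$ to contain a homogeneous element.

Several ideas have antecedents. Kussin, Lenzing and Meltzer \cite{KLM}
related graded invariant subspaces of nilpotent operators to the weighted
projective line of type $(2,3,p)$. Lemma \ref{L:lift} is a form of
Weil's criterion for the existence of a connection. Its use for counting
parameters follows Crawley-Boevey's treatment of quivers \cite{CB}.
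Lemma \ref{L:rep} adapts the isotropy argument familiar from nilpotent
cones and moment maps. Lemma \ref{L:degen} is in the spirit of
semistable reduction.

\section{Proof of Theorem \ref{T:main}}

If an algebraic group $H$ acts on a constructible set $X$, then
$\md(H:X)=\max_s(\dim X_s-s)$, where $X_s$ is the union of the orbits of
dimension $s$. We use the following standard facts.
\begin{enumerate}
\item[(M1)] The modality of a finite union is the maximum of the
modalities. If $H'\sub H$ stabilizes $X'\sub X$, then
$\md(H:H\cdot X')\le\md(H':X')$.
\item[(M2)] Let $H'$ act on $X'$, and let $X'\to X$ be a morphism such
that the preimage of each $H$-orbit lies in finitely many $H'$-orbits.
Then $\md(H':X')\le\md(H:X)$.
\item[(M3)] For an $H$-module $V$ we have $\md(H:V)=\md(H:V^*)$.
\end{enumerate}
The first two follow from Rosenlicht's theorem on geometric quotients.
The third is Pyasetskii's argument \cite{Py}: both sides equal
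$\dim\{(v,\xi)\mid\xi(\Lie H\cdot v)=0\}-\dim V$.

Let $\ft_\Q\sub\ft$ be the rational span of the cocharacters. Given
$\gamma\in\ft_\Q$, subscripts denote eigenspaces of $\ad\gamma$, as in
$\fg_j$, $\fu_1$ and $(\fg/\fp)_{-1}$, and $G_0$, $P_0$ denote the
centralizers of $\gamma$. We call $\gamma$ \emph{integral} if all roots
take integer values on it. We identify $\fg/\fp$, as a $T$-module, with
the sum of the root spaces outside $\fp$. A non-degenerate invariant form
$\langle\,,\rangle$ on $\fg$ makes $\fg/\fp$ dual to $\fu$. It also makes
$(\fg/\fp)_{-1}$ dual to $\fu_1$ as a $P_0$-module.

For a subsystem $\Psi$, let $G_\Psi\supseteq T$ be the corresponding
connected reductive subgroup. It has the parabolic subgroup
$P\cap G_\Psi$, and $\mu(P\cap G_\Psi)\le\mu(P)$. We shall pass to the
adjoint group of $G_\Psi$, keeping the image of $\chi$. For this reason,
our lemmas use only that $\chi$ is integral, vanishes on $\Phi_L$, and
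has values in $\{1,\dots,\ell\}$ on the roots of $\fu$.

\subsection*{Conical orbits and the lower bound}

An element $x\in\fu$ is conical precisely when its stabilizer in
$P\times\C^\times$ maps onto $\C^\times$. A maximal torus of the
stabilizer then also maps onto $\C^\times$. Conjugating into $T$, we get
$$
\fu^{\mathrm{con}}=\bigcup_{\gamma\in\ft_\Q}P\cdot\fu_1,
$$
and only finitely many subspaces $\fu_1$ occur.

Let $K=G_\Psi$ and $\fk=\Lie K$. The decomposition
$\fg=\fk\oplus\fk^\perp$ is $K$-stable, and it is compatible with $\fp$
and with the grading. Hence
$$
[\fp,x]\cap\fu_1\cap\fk=[\fp_0\cap\fk,x]
\qquad(x\in\fu_1\cap\fk).
$$
By Richardson's tangent space argument \cite{Ri}, each $P$-orbit meets
$\fu_1\cap\fk$ in finitely many $(P_0\cap K)$-orbits. So (M2) gives
\begin{equation}\label{e:sub}
\md(P:\fu^{\mathrm{con}})\ge\md(P_0\cap K:\fu_1\cap\fk).
\end{equation}
Taking $K=G$, and using (M1) and (M3), we obtain
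\begin{equation}\label{e:con}
\md(P:\fu^{\mathrm{con}})=\max_{\gamma\in\ft_\Q}\md(P_0:(\fg/\fp)_{-1}).
\end{equation}

For $\gamma\in\ft_\Q$ with integer values on $\Psi$, let $n_k(\gamma)$ be
the number of $\alpha\in\Psi^+$ such that $k$ divides $\alpha(\gamma)$.
Put
$$
\delta_\Psi(\gamma,\gamma')=|\Psi^+|-n_2(\gamma)-n_3(\gamma')-\rank\Psi.
$$

\begin{lem}\label{L:roots}
We always have $\delta_\Psi(\gamma,\gamma')\le\sigma(\Psi)$. Moreover,
there is $\gamma\in\ft_\Q$ with values in $\Z_{\ge0}$ on $\Psi^+$ such
that
$$
|\{\alpha\in\Psi^+\mid\alpha(\gamma)=1\}|
-|\{\alpha\in\Psi^+\mid\alpha(\gamma)=0\}|-\rank\Psi\ge\sigma(\Psi).
$$
\end{lem}

\begin{proof}
Let $\rho^\vee$ be half the sum of the positive coroots of $\Psi$. By
Kostant's theorem, the number of positive roots of height $j$ is the
number of exponents that are at least $j$. So
$n_k(\rho^\vee)=\sum_i\lfloor m_i/k\rfloor$, and
$\delta_\Psi(\rho^\vee,\rho^\vee)=\sigma(\Psi)$.

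We claim that $n_k(\gamma)\ge n_k(\rho^\vee)$. Adding a multiple of
$k\rho^\vee$, we may assume that $\gamma$ is strictly dominant. By Weyl's
character formula for the dual root system,
$$
\prod_{\alpha\in\Psi^+}
\frac{1-z^{\alpha(\gamma)}}{1-z^{\alpha(\rho^\vee)}}
$$
is a polynomial in $z$. Its order at a primitive $k$th root of unity is
$n_k(\gamma)-n_k(\rho^\vee)$. This proves the claim and the first
assertion.

Now choose $\gamma$ of minimal length in the coweight lattice of $\Psi$
subject to $\delta_\Psi(\gamma,\gamma)=\sigma(\Psi)$. We may take it
dominant. Suppose that $j=\alpha(\gamma)$ is $5$ or at least $7$ for some
$\alpha\in\Psi$. Put $i=2$ in the first case and $i=6$ in the second, and
let $\gamma'=\gamma-i\alpha^\vee$. Modulo $2$, and also modulo $3$, the
coweight $\gamma'$ is congruent to $\gamma$ or to its reflection
$\gamma-j\alpha^\vee$. So it has the same $n_2$ and $n_3$. But
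$|\gamma'|^2=|\gamma|^2-i(j-i)|\alpha^\vee|^2<|\gamma|^2$, a
contradiction.

Thus the values of $\gamma$ on $\Psi^+$ lie in $\{0,1,2,3,4,6\}$. To
$|\Psi^+|-n_2(\gamma)-n_3(\gamma)$ a root of value $1$ contributes $1$, a
root of value $0$ contributes $-1$, and any other root contributes at
most $0$. The second assertion follows.
\end{proof}

Take $\gamma$ as in Lemma \ref{L:roots} and $K=G_\Psi$. Let $a_i$ and
$b_i$ count the roots of value $i$ in $\Psi^+$ and in $\Psi^+\cap\Phi_L$,
respectively. Then
$$
\dim(\fu_1\cap\fk)=a_1-b_1,\qquad \dim(P_0\cap K)=\dim T+a_0+b_0.
$$
The centre of $K$ has dimension $\dim T-\rank\Psi$ and acts trivially.
So the right-hand side of \eqref{e:sub} is at least
$a_1-a_0-\rank\Psi-b_0-b_1\ge\sigma(\Psi)-|\Psi^+\cap\Phi_L|$. Therefore
\begin{equation}\label{e:lower}
\md(P:\fu^{\mathrm{con}})\ge\mu(P).
\end{equation}

\subsection*{Modular differential equations}

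In this subsection and the next, $G$ is semisimple of adjoint type and
$\langle\,,\rangle$ is the Killing form. Put
$$
N=\max(6,\ell+1),\qquad\lambda=\chi/N,\qquad\theta=\exp(2\pi i\lambda).
$$
The eigenvalues of $\ad\lambda$ lie in $(-1,1)$. We have $\theta^N=1$ and
$\fg^\theta=\fl$, and $\Ad(P)\lambda=\lambda+\fu$.

Let $\cM_k$ be the space of modular forms of even weight $k$ for
$\SL_2(\Z)$. Recall that $\cM_k=0$ if $k<0$ or $k=2$, and that for every
other even $k$ there is a form with constant term $1$. Fix
$\gamma\in\ft_\Q$. For $n\in\Q$ put
$$
\cA_n=\bigoplus_{j\in n+\Z}\fg_j\otimes\cM_{2n-2j}.
$$
Evaluation at the cusp maps $\cA_n$ onto
$$
W_n=\fg_n\oplus\fg_{n-2}\oplus\fg_{n-3}\oplus\fg_{n-4}\oplus\cdots.
$$
The absence of $\fg_{n-1}$ is what links these spaces to our orbits.

For $a\in\cA_1$ put $R(a)=\gamma/6+a(\infty)$. Define
$$
\cC=\{a\in\cA_1\mid R(a)\in\Ad(G)\lambda\}.
$$
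Let $\pi:\cC\to G/P$ send $a$ to $gP$, where $R(a)=\Ad(g)\lambda$. The
fibre over $gP$ is given by the condition $R(a)\in\Ad(g)(\lambda+\fu)$.

Call $\xi\in(\fg/\fp)_{-1}$ \emph{distinguished} if its stabilizer in
$P_0$ contains no non-trivial torus. The distinguished elements form a
constructible set $X$: its complement is a finite union of
$P_0$-saturations of fixed spaces of subtori of $T$.

\begin{lem}\label{L:lift}
If $\xi\in X$, then $\exp(\xi)P\in\pi(\cC)$.
\end{lem}

\begin{proof}
The orthogonal complement of $\fu_0+[\xi,\fu_1]$ in $\fg_0$ is
$\{y\in\fp_0\mid[y,\xi]\in\fp\}$. This is the Lie algebra of the
stabilizer of $\xi$, so it consists of nilpotent elements. A nilpotent
element of $\fg_0$ is orthogonal to $\gamma$, and a nilpotent element of
$\fp$ is orthogonal to $\lambda$. Hence
$$
\gamma/6-\lambda=x_0+[\xi,x_1]
$$
for some $x_0\in\fu_0$ and $x_1\in\fu_1$. The element
$\Ad(\exp\xi)(\lambda+x_0+x_1)$ has components only in integer degrees at
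most $1$, and its component of degree $0$ is $\gamma/6$. So it lies in
$\gamma/6+W_1$, and equals $R(a)$ for some $a\in\cA_1$.
\end{proof}

Let $\tau$ be the coordinate on the upper half-plane, let
$q=e^{2\pi i\tau}$ and $D=q\,d/dq$, and let $E_2=1-24q-\cdots$ be the
Eisenstein series of weight two. Let $H\supseteq T$ be the subgroup
attached to the subsystem of roots with $\alpha(\gamma)\in\Z$. For
$a\in\cC$, consider the equation
\begin{equation}\label{e:ode}
(DY)Y^{-1}=-A,\qquad A=\tfrac16E_2\,\gamma+a,
\end{equation}
for a holomorphic map $Y$ from the upper half-plane to $H$.

Let $g\in\SL_2(\Z)$ have bottom row $(c,d)$. Choose a branch of
$\log(c\tau+d)$, and put $J_g(\tau)=\exp(-2\log(c\tau+d)\gamma)\in T$.
Every $F\in\cA_n$ satisfies
\begin{equation}\label{e:aut}
F(g\tau)=(c\tau+d)^{2n}\Ad(J_g(\tau))F(\tau).
\end{equation}
Also $E_2(g\tau)=(c\tau+d)^2E_2(\tau)+12c(c\tau+d)/(2\pi i)$. The last
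term cancels the derivative of $J_g$, so $J_g(\tau)^{-1}Y(g\tau)$ again
solves \eqref{e:ode}. Therefore
\begin{equation}\label{e:mon}
Y(g\tau)=J_g(\tau)\,Y(\tau)\,\rho(g)^{-1}
\end{equation}
for a constant $\rho(g)\in H$.

Let $s_2$, $s_3$, $s_\infty$ be the usual generators of $\PSL_2(\Z)$.
They have orders $2$, $3$, $\infty$ and product $1$, and
$s_\infty\tau=\tau+1$. We take $J_{s_\infty}=1$. At $q=0$ equation
\eqref{e:ode} has a regular singularity, with $A(\infty)=R(a)$. No
non-zero integer is an eigenvalue of $\ad R(a)$. The standard normal form
at a non-resonant singularity gives
\begin{equation}\label{e:cusp}
Y=Y_0(q)\,q^{-R(a)}\,h,
\end{equation}
where $h\in H$, and $Y_0$ is holomorphic at $0$ with $Y_0(0)=1$. In
particular, $\rho(s_\infty)$ is conjugate to $\theta$.

Suppose for the rest of this subsection that $\gamma$ is integral. Then
$H=G$, the factor $J_g$ does not depend on the branch or on the sign of
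$g$, and $\rho$ is a homomorphism from
$$
\Delta=\langle s_2,s_3,s_\infty\mid
s_2^2=s_3^3=s_\infty^N=s_2s_3s_\infty=1\rangle
$$
to $G$. For $k=2,3$, evaluate \eqref{e:mon} at the fixed point of $s_k$.
This shows that $\rho(s_k)$ is conjugate to $\exp(\pm2\pi i\gamma/k)$,
with a sign that depends only on $s_k$. Let $\cR\sub\Hom(\Delta,G)$ be
the closed subvariety of homomorphisms sending the three generators into
these three conjugacy classes. For $\rho\in\cR$, the number
\begin{equation}\label{e:e}
e=\frac12\Bigl(\dim\fg-\sum_{k=2,3,\infty}\dim\fg^{\rho(s_k)}\Bigr)
=\dim\fu-n_2(\gamma)-n_3(\gamma)-\rank G
\end{equation}
does not depend on $\rho$. Here $n_k$ is computed in $\Phi$.

\begin{lem}\label{L:count}
If $\gamma$ is integral and $X\ne\varnothing$, then
$\dim\cR\ge\dim G+e+\md(P_0:X)$.
\end{lem}

\begin{proof}
The group $I=G_0\exp(\fg_{\le-2})$ has Lie algebra $W_0$. It stabilizes
$\gamma/6+W_1$, and hence also $\pi(\cC)$.

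Suppose that $\exp(\xi')P=g\exp(\xi)P$, with $\xi,\xi'\in X$ and
$g\in I$, and let $g_0\in G_0$ be the Levi part of $g$. Then
$\exp(-\xi')g\exp(\xi)$ lies in
$P\cap G_0\exp(\fg_{<0})=P_0\exp(\fp_{<0})$. Reducing modulo
$\exp(\fg_{\le-2})$, we find that $g_0\in P_0$ and
$\Ad(g_0)\xi-\xi'\in\fp$. So $\xi$ and $\xi'$ are $P_0$-conjugate. By
Lemma \ref{L:lift} and (M2),
$$
\md(I:\pi(\cC))\ge\md(P_0:X).
$$

We have $W_1=W_0^\perp$. So $\dim(W_1\cap\Ad(g)\fu)$ is the codimension
of the $I$-orbit of $gP$ in $G/P$. The dimension of a non-empty fibre
$\pi^{-1}(gP)$ is this number plus $\dim\cA_1-\dim W_1$. Hence
$$
\dim\cC\ge\md(P_0:X)+\dim\fu+\dim\cA_1-\dim W_1.
$$
For $j\ge1$, the dimension formula for modular forms says that
$\dim\cM_{2j}-\dim\cS_{2j+2}$ is the number of elements of $\{2,3\}$ that
divide $j$. Pairing $\fg_j$ with $\fg_{-j}$, and adding $\dim\fg_0$, we
get
$$
\dim\cA_0-(\dim\cA_1-\dim W_1)=\rank G+n_2(\gamma)+n_3(\gamma).
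$$
Thus
\begin{equation}\label{e:dimC}
\dim\cC-\dim\cA_0\ge\md(P_0:X)+e.
\end{equation}

Fix a base point $\tau_0$. Sending $(a,g)$ to the monodromy of the
solution with $Y(\tau_0)=g$ defines a holomorphic map
$\cC\times G\to\cR$. By \eqref{e:dimC}, it suffices to show that the
kernel of its differential at a smooth point has dimension at most
$\dim\cA_0$.

Take a tangent vector $(\dot a,\dot g)$ in that kernel, and put
$\varphi=\dot YY^{-1}$. Differentiating \eqref{e:ode} gives
$$
D\varphi+[A,\varphi]=-\dot a.
$$
So $\varphi$ determines $\dot a$, and $\varphi(\tau_0)$ determines
$\dot g$. Since $\dot\rho=0$, equation \eqref{e:mon} shows that $\varphi$
satisfies \eqref{e:aut} with $n=0$. The functions $A$ and $\dot a$ are
bounded near the cusp, so $\varphi$ has at worst a pole at $q=0$. A
leading term $\varphi_mq^m$ with $m<0$ would satisfy
$(m+\ad R(a))\varphi_m=0$, which is impossible. Hence $\varphi\in\cA_0$,
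as required.
\end{proof}

\subsection*{Representations of triangle groups}

Since $N\ge6$, the group $\Delta$ acts properly and cocompactly on the
Euclidean or hyperbolic plane, preserving orientation. We need two
standard facts about a finite-dimensional complex $\Delta$-module $V$,
see \cite{We}. The cup product
$H^1(\Delta,V)\times H^1(\Delta,V^*)\to\C$ is a perfect pairing, and
\begin{equation}\label{e:weil}
\dim H^1(\Delta,V)=\dim V-\sum_{k=2,3,\infty}\dim V^{s_k}
+\dim V^\Delta+\dim(V^*)^\Delta.
\end{equation}
We write $h^i(V)=\dim H^i(\Delta,V)$.

A homomorphism to a connected reductive group $M$ is \emph{irreducible}
if its image lies in no proper parabolic subgroup. The Zariski closure of
the image is then reductive. Also $\fm^\Delta$ is the centre $\fz(\fm)$,
because the semisimple or nilpotent part of a non-central fixed vector
would yield such a parabolic subgroup.

\begin{lem}\label{L:rep}
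If $\cR\ne\varnothing$, there are a Levi subgroup $M\supseteq T$ of $G$
and an irreducible homomorphism $\rho_M:\Delta\to M$, with
$\rho_M(s_\infty)=\theta$, such that
$$
\dim\cR\le\dim G+e+\tfrac12h^1(\fm).
$$
\end{lem}

\begin{proof}
Let $Z$ be a component of $\cR$ of maximal dimension. For a parabolic
subgroup $Q$, the set $G\cdot(Z\cap\Hom(\Delta,Q))$ is closed, since
$G/Q$ is projective. Choose $Q$ minimal such that this set is $Z$. Choose
a component $Z'$ of $Z\cap\Hom(\Delta,Q)$ such that $G\times Z'\to Z$ is
dominant, and let $\rho\in Z'$ be general.

Let $M$ be a Levi factor of $Q$, and let $\rho_M$ be the projection of
$\rho$ to $M$. By minimality of $Q$, it is irreducible. It lies in $\cR$,
being a limit of conjugates of $\rho$.

Let $\fq_u$ be the Lie algebra of the unipotent radical of $Q$. Let
$U'\sub U$ be the images of $H^1(\Delta,\fq_u)$ and $H^1(\Delta,\fq)$ in
$H^1(\Delta,\fg)$, where $\Delta$ acts through $\rho$. By generic
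smoothness, the tangent space $T_\rho Z$ is contained in the sum of the
coboundaries and the cocycles with values in $\fq$. So
$$
\dim Z\le\dim G-h^0(\fg)+\dim U.
$$
Since $\langle\fq,\fq_u\rangle=0$, the spaces $U$ and $U'$ are orthogonal
for the cup product. Thus $\dim U+\dim U'\le h^1(\fg)$. The exact
sequence $0\to\fq_u\to\fq\to\fm\to0$ gives $\dim U-\dim U'\le h^1(\fm)$.
By \eqref{e:e} and \eqref{e:weil}, we have $h^1(\fg)=2e+2h^0(\fg)$.
Together these give the stated inequality.

Finally, conjugate $M$ and $\rho_M$ so that $\rho_M(s_\infty)=\theta$. A
maximal torus of $M$ containing $\theta$ lies in $C_G(\theta)^\circ=L$,
and a further conjugation by $L$ takes it to $T$.
\end{proof}

\begin{lem}\label{L:h1}
For $M$ and $\rho_M$ as in Lemma \ref{L:rep}, we have
$\frac12h^1(\fm)\le\mu(P)$. If $N=6$, then $\fg_{\bar1}$ contains a
subspace of dimension $\frac12h^1(\fm)$ consisting of commuting
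semisimple elements.
\end{lem}

\begin{proof}
Let $\Psi$ be the root system of $M$. For $k=2,3$, the element
$\rho_M(s_k)$ is $M$-conjugate to $\exp(2\pi i\gamma_k/k)$ for some
integral $\gamma_k$. Since $\fm^\Delta=\fz(\fm)$, formula \eqref{e:weil}
gives
$$
\tfrac12h^1(\fm)=\delta_\Psi(\gamma_2,\gamma_3)-|\Psi^+\cap\Phi_L|.
$$
This is at most $\mu(P)$ by Lemma \ref{L:roots}.

If $N=6$, then $\Delta=\Lambda\rtimes\langle s_\infty\rangle$ with
$\Lambda\cong\Z^2$, and $s_\infty$ acts on $\Lambda\otimes\C$ with
eigenvalues $e^{\pm\pi i/3}$. The $\Delta$-module $\fm$ is semisimple, so
it is semisimple for $\Lambda$ by Clifford's theorem. Hence
$\fa=\fm^\Lambda$ is a reductive algebraic subalgebra, on which
$\langle\,,\rangle$ is non-degenerate. Non-trivial characters of
$\Lambda$ have no cohomology, so
$H^1(\Delta,\fm)=\Hom(\Lambda,\fa)^{s_\infty}$. This space has dimension
$\dim\fa_{\bar1}+\dim\fa_{\bar5}=2\dim\fa_{\bar1}$.

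Now $\fa^\theta=\fm^\Delta$ is central, so $\theta$ fixes no non-zero
vector of $[\fa,\fa]$. Every automorphism of a non-zero semisimple Lie
algebra fixes a non-zero vector. Thus $\fa$ is the Lie algebra of a
torus, and $\fa_{\bar1}$ is the required subspace.
\end{proof}

\subsection*{Proof of (1)}

Let $G$ again be any connected reductive group.

\begin{prop}\label{P:graded}
For every $\gamma\in\ft_\Q$ we have $\md(P_0:(\fg/\fp)_{-1})\le\mu(P)$.
If $\ell\le5$, this modality is also at most $r(P)$.
\end{prop}

\begin{proof}
Let $\xi\in(\fg/\fp)_{-1}$, and let $S$ be a maximal torus of its
stabilizer in $P_0$. After conjugation by $P_0$, we have $S\sub T$. Put
$$
\Psi=\{\alpha\in\Phi\mid\alpha(\gamma)\in\Z,\ \alpha|_S=1\},
\qquad K=G_\Psi.
$$
Then $\xi\in(\fk/(\fp\cap\fk))_{-1}$. The connected centre of $K$ contains
$S$ and fixes $\xi$, so it equals $S$. Hence $\xi$ is distinguished for
the adjoint group of $K$, for which $\gamma$ is integral.

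There are finitely many $\Psi$. By (M1), it is enough to bound the
modality of the distinguished set for each of them. Lemmas \ref{L:count}
and \ref{L:rep}, applied to the adjoint group of $K$, bound it by a
number $\frac12h^1(\fm)$. By Lemma \ref{L:h1}, this number is at most
$\mu(P\cap K)\le\mu(P)$. If $\ell\le5$ it is also at most $r(P)$, because
$\fk_{\bar1}\sub\fg_{\bar1}$.
\end{proof}

Part (1) follows from \eqref{e:con}, \eqref{e:lower} and Proposition
\ref{P:graded}.

\subsection*{Proof of (2)}

Assume that $\ell\le5$, so that $N=6$. We first show that a distinguished
element has no non-trivial deformations of higher degree.

\begin{lem}\label{L:vanish}
Let $G$ be semisimple of adjoint type, let $\gamma\in\ft_\Q$, and let
$\xi\in(\fg/\fp)_{-1}$ be distinguished. For every rational
$\varepsilon>0$, the map $\fp_\varepsilon\to(\fg/\fp)_{\varepsilon-1}$,
$y\mapsto[y,\xi]$, is surjective.
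\end{lem}

\begin{proof}
Put $n=1-\varepsilon$. By duality, we must show that there is no non-zero
$x\in\fu_n$ with $[\xi,x]\in\fu$. Suppose that there is one. The element
$\Ad(\exp\xi)(x-[\xi,x])$ has component $x$ in degree $n$ and component
$0$ in degree $n-1$. So it lies in $W_n$, and there is a non-zero
$F\in\cA_n$ with
$$
F(\infty)\in\Ad(\exp\xi)\fu.
$$
By Lemma \ref{L:lift}, choose $a\in\cC$ with $\pi(a)=\exp(\xi)P$, and let
$Y$ solve \eqref{e:ode}. With $\eta$ the Dedekind eta function, put
$$
f=\eta^{-4n}\Ad(Y^{-1})F.
$$
This is a non-zero holomorphic function with values in the $H$-module
$V=\bigoplus_{j\in n+\Z}\fg_j$.

We claim that $f$ decays at the cusp. The operator $\ad R(a)$ is
semisimple. Its eigenvalues are at least $-5/6$ on $\fg$, and at least
$1/6$ on $\Ad(\exp\xi)\fu$. Since
$\Ad(Y_0^{-1})F=F(\infty)+O(q)$, equation \eqref{e:cusp} gives
$\Ad(Y^{-1})F=O(|q|^{1/6})$ in vertical strips. As $|\eta^4|$ is
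asymptotic to $|q|^{1/6}$, we get
\begin{equation}\label{e:decay}
f=O(|q|^{\varepsilon/6}).
\end{equation}

By \eqref{e:aut}, \eqref{e:mon} and the transformation law of $\eta$,
there are constants $\kappa_g\ne0$ with
\begin{equation}\label{e:proj}
f(g\tau)=\kappa_g\Ad(\rho(g))f(\tau).
\end{equation}
Changing the branch of the logarithm, or the sign of $g$, multiplies
$J_g$ and $\rho(g)$ by a power of $\exp(2\pi i\gamma)$. This element is
central in $H$ and acts on $V$ as a scalar. So $\rho$ defines a
projective representation of $\PSL_2(\Z)$ on $V$. It factors through
$\Delta$, because $\rho(s_\infty)^6=1$.

Lifts to $\GL(V)$ of two generators of $\Lambda\sub\Delta$ commute up to
a scalar. Taking determinants shows that this scalar is a root of unity.
Hence there is a torsion-free subgroup $\Gamma$ of finite index in
$\PSL_2(\Z)$ whose elements act on $V$ by commuting operators. Choose a
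complete flag in $V$ stable under them. Project $f$ to the top quotient
of the smallest member of the flag that contains its image. We obtain a
non-zero scalar holomorphic function $f_1$ such that $f_1(g\tau)$ is a
constant multiple of $f_1(\tau)$ for each $g\in\Gamma$.

The form $df_1/f_1$ is therefore $\Gamma$-invariant. Its poles in the
upper half-plane have positive residues. For any $g\in\PSL_2(\Z)$,
equation \eqref{e:proj} expresses $f_1(g\tau)$ as a linear functional of
$f(\tau)$, so it satisfies the bound \eqref{e:decay}. Thus, in a local
parameter $z$ at any cusp of $\Gamma$, we have $f_1=z^su(z)$, where $u$
is holomorphic, $u(0)\ne0$ and $\operatorname{Re}s>0$.

So $df_1/f_1$ is a meromorphic form on the compact modular curve of
$\Gamma$. It has at least one pole, and all its residues have positive
real part. This contradicts the residue theorem.
\end{proof}

\begin{lem}\label{L:degen}
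Every $P$-orbit in $\fg/\fp$ meets $(\fg/\fp)_{-1}$ for some
$\gamma\in\ft_\Q$.
\end{lem}

\begin{proof}
Fix an orbit. Consider pairs $(\gamma,\xi)$, with $\gamma\in\ft_\Q$ and
$\xi$ in the orbit, such that $\xi\in(\fg/\fp)_{\ge-1}$. They exist, since
we can take $\gamma=0$. Let $\xi_0$ be the component of $\xi$ of degree
$-1$, and choose the pair so that $\dim P\cdot\xi_0$ is maximal.

Conjugating by $P_0$, we may assume that the stabilizer of $\xi_0$ in
$P_0$ has a maximal torus $S\sub T$. Let $C$ be a graded $S$-stable
complement to $[\fp,\xi_0]$ in $\fg/\fp$. Conjugating by
$\exp(\fp_{>0})$, one degree at a time, we may assume that
$\xi=\xi_0+v$ with $v\in C_{>-1}$.

We claim that $S$ fixes $v$. If not, some cocharacter $\nu$ of $S$ has a
negative weight on a component of $v$. Replace $\gamma$ by $\gamma+s\nu$,
where $s>0$ is the least number for which a component of $v$ reaches
degree $-1$. This is again an admissible pair. Its component of degree
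$-1$ is $\xi_0+v_1$, where $0\ne v_1\in C$ has only negative
$\nu$-weights.

As $t\to\infty$, the points $\nu(t)(\xi_0+v_1)$ tend to $\xi_0$ inside
$(\xi_0+C)\setminus\{\xi_0\}$. By the choice of $C$, the point $\xi_0$ is
isolated in $P\cdot\xi_0\cap(\xi_0+C)$. So $P\cdot\xi_0$ lies in the
boundary of $P\cdot(\xi_0+v_1)$. This contradicts maximality, and proves
the claim.

Thus $\xi\in\fk/(\fp\cap\fk)$, where $K=C_G(S)$, and $\xi_0$ is
distinguished for the adjoint group of $K$. By Lemma \ref{L:vanish}, we
have $v\in[\fp,\xi_0]$. Since $v\in C$, it follows that $v=0$.
\end{proof}

As $\gamma$ varies, only finitely many pairs $(P_0,(\fg/\fp)_{-1})$ occur.
So (M1), (M3), Lemma \ref{L:degen} and Proposition \ref{P:graded} give
$\md(P:\fu)=\md(P:\fg/\fp)\le r(P)$. With \eqref{e:lower}, we have
$$
\mu(P)\le\md(P:\fu)\le r(P).
$$
It remains to show that $r(P)\le\mu(P)$.

Let $\fc\sub\fg_{\bar1}$ be a subspace of dimension $r(P)$ consisting of
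commuting semisimple elements. Let $S$ be a maximal torus of $C_L(\fc)$.
Conjugating by $L$, we may assume that $S\sub T$. Write
$K=C_G(S)=G_\Psi$. Choose $c\in\fc$ with the same centralizer as $\fc$,
and let $\fa$ be the centralizer of $c$ in $\fk$.

The Lie algebra $\fa_{\bar0}$ is reductive, and $\Lie S$ is a central
Cartan subalgebra of it. So $\fa_{\bar0}=\Lie S$. Since $c$ is
semisimple, $\ad c$ induces an isomorphism
$\fk_{\bar0}/\fa_{\bar0}\to\fk_{\bar1}/\fa_{\bar1}$. Hence
$$
r(P)\le\dim\fa_{\bar1}=\dim\fk_{\bar1}-\dim\fk_{\bar0}+\dim S.
$$
Put $b=|\Psi^+\cap\Phi_L|$. Sorting the roots by their values on $\chi$
modulo $6$ gives
$$
\dim\fk_{\bar1}=\delta_\Psi(\chi,\chi)+\rank\Psi+b,\qquad
\dim\fk_{\bar0}=\dim T+2b.
$$
Also $\dim S\le\dim T-\rank\Psi$. By Lemma \ref{L:roots},
$$
r(P)\le\delta_\Psi(\chi,\chi)-b\le\sigma(\Psi)-b\le\mu(P).
$$
This proves (2).

\subsection*{Proof of (3)}

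The number of orbits is finite exactly when the modality is zero. If
$\ell\ge6$, then there are infinitely many orbits, by the results recalled
in the introduction \cite{HR,JR}. If $\ell\le5$, then by (2) finiteness
is equivalent to $r(P)=0$. The semisimple part of an element of
$\fg_{\bar1}$ lies in $\fg_{\bar1}$. So $r(P)=0$ if and only if every
element of $\fg(1)\oplus\fg(-5)$ is nilpotent. \qed

\begin{thebibliography}{GMR}

\bibitem[BH]{BH} T.~Br\"ustle and L.~Hille, \emph{Finite, tame, and wild
actions of parabolic subgroups in $\GL(V)$ on certain unipotent
subgroups}, J. Algebra \textbf{226} (2000), 347--360.

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for
representations of quivers}, Compositio Math. \textbf{126} (2001),
257--293.

\bibitem[GG]{GG} R.~Goddard and S.~M.~Goodwin, \emph{On commuting
varieties of parabolic subalgebras}, arXiv:1606.02262.

\bibitem[GHR]{GHR} S.~M.~Goodwin, L.~Hille and G.~R\"ohrle, \emph{Orbits
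of parabolic subgroups on metabelian ideals}, arXiv:0711.3711.

\bibitem[GMR]{GMR} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{The
modality of a Borel subgroup in a simple algebraic group of type $E_8$},
Experiment. Math., doi:10.1080/10586458.2018.1468289.

\bibitem[HR]{HR} L.~Hille and G.~R\"ohrle, \emph{A classification of
parabolic subgroups of classical groups with a finite number of orbits on
the unipotent radical}, Transform. Groups \textbf{4} (1999), 35--52.

\bibitem[JR]{JR} U.~J\"urgens and G.~R\"ohrle, \emph{MOP---algorithmic
modality analysis for parabolic group actions}, Experiment. Math.
\textbf{11} (2002), 57--67.

\bibitem[KLM]{KLM} D.~Kussin, H.~Lenzing and H.~Meltzer, \emph{Nilpotent
operators and weighted projective lines}, arXiv:1002.3797.

\bibitem[PR]{PR} V.~Popov and G.~R\"ohrle, \emph{On the number of orbits
of a parabolic subgroup on its unipotent radical}, in: Algebraic Groups
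and Lie Groups, Cambridge Univ. Press, 1997, 297--320.

\bibitem[Py]{Py} V.~S.~Pyasetskii, \emph{Linear Lie groups acting with
finitely many orbits}, Funct. Anal. Appl. \textbf{9} (1975), 351--353.

\bibitem[Ri]{Ri} R.~W.~Richardson, \emph{Conjugacy classes in Lie
algebras and algebraic groups}, Ann. of Math. \textbf{86} (1967), 1--15.

\bibitem[Ro]{Ro} G.~R\"ohrle, \emph{A note on the modality of parabolic
subgroups}, Indag. Math. (N.S.) \textbf{8} (1997), 549--559.

\bibitem[Vi]{Vi} \`E.~B.~Vinberg, \emph{The Weyl group of a graded Lie
algebra}, Math. USSR-Izv. \textbf{10} (1976), 463--495.

\bibitem[We]{We} A.~Weil, \emph{Remarks on the cohomology of groups},
Ann. of Math. \textbf{80} (1964), 149--157.

\end{thebibliography}

\end{document}
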